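\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\K{\mathbb{K}}
\newcommand\E{\mathbb{E}}
\newcommand\cE{\mathcal{E}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cU{\mathcal{U}}
\newcommand\cP{\mathcal{P}}
\newcommand\cT{\mathcal{T}}
\newcommand\bX{\mathbf{X}}
\newcommand\bW{\mathbf{W}}
\newcommand\e{\varepsilon}
\newcommand\nor[2]{\left\|#1\right\|_{#2}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Id}{Id}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{hypo}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
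\newtheorem{remark}{Remark}[section]

\title{On global control in optimal time for the critical Klein-Gordon equation on a 3-D compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the defocusing quintic Klein-Gordon equation on a compact manifold of dimension three, with a control supported in an open set $\omega$. We prove that any two states of the energy space can be joined in time $T$ if and only if every geodesic of length $T$ meets $\omega$. There is no condition on the size of the data or on the refocusing of geodesics, and the time is that of the linear equation. The proof sends from $\omega$ a random superposition of Gaussian beams, whose nonlinear interaction acts as a force outside $\omega$. It also applies to the cubic equation on manifolds without conjugate points.
\end{abstract}

\noindent{\bf AMS subject classifications.} 93B05, 93C20, 35L71, 58J45
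\tableofcontents

\section*{Introduction}

Let $M$ be a smooth compact Riemannian manifold of dimension three without boundary, and let $\omega\subset M$ be open. This article deals with the exact controllability of the defocusing energy-critical equation
\begin{equation}\label{eq:main}
\left\{
\begin{array}{rcl}
\Box u+u+|u|^4u&=&g\quad\text{on } [0,T]\times M,\\
(u,\partial_tu)(0)&=&(u_0,u_1)\in\cE .
\end{array}\right.
\end{equation}
Here $\Box=\partial_t^2-\Delta$, $\cE=H^1(M)\times L^2(M)$, and the control $g$ is supported in $\omega$. Solutions may be real or complex valued. For the linear equation, controllability is governed by the condition of Rauch and Taylor \cite{RT} and Bardos, Lebeau and Rauch \cite{BLR}.

\begin{hypo}[Geometric Control Condition in time $T$]\label{GCC}
Every unit speed geodesic $\gamma:[0,T]\to M$ meets $\omega$.
\end{hypo}

The usual way to control large solutions is to damp them until a local result applies. For subcritical nonlinearities this was done by Dehman, Lebeau and Zuazua \cite{DLZ}, and by Joly and Laurent \cite{JL} under the Geometric Control Condition alone. The resulting time depends on the size of the data. Dehman and Lebeau \cite{DL} reached the linear time for data with small low frequencies. Laurent and Loyola \cite{LL} proved unique continuation and nonlinear observability in the linear time, again in the subcritical case. Whether all data can be controlled in one fixed time was asked in \cite{DLZ}, and is listed as open by Coron, Krieger and Xiang \cite{CKX}.

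The critical equation was treated on $\R^3$ by Dehman and G\'erard \cite{DG}, and on compact manifolds by Laurent \cite{L}, whose result is the closest to ours. It says that for each $R_0$ there are $T$ and $\delta$ such that two states of norm at most $R_0$ in $\cE$ can be joined in time $T$, under two further restrictions:

(a) both states have norm at most $\delta$ in $L^2\times H^{-1}$;

(b) the Geometric Control Condition holds in a time smaller than $T_{focus}$, the first time at which a set of positive measure of geodesics issued from a point can meet again.

\noindent We remove both restrictions, as well as the dependence of the time on $R_0$.

\begin{theorem}\label{thm:main}
Let $T>0$. The following properties are equivalent.
\begin{enumerate}
\item[(i)] Assumption \ref{GCC} holds.
\item[(ii)] For all $(u_0,u_1)$ and $(\tilde u_0,\tilde u_1)$ in $\cE$, there is $g\in C([0,T],L^2)$, compactly supported in $(0,T)\times\omega$, such that the strong solution of \eqref{eq:main} satisfies $(u,\partial_tu)(T)=(\tilde u_0,\tilde u_1)$.
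\item[(iii)] For all $(u_0,u_1)\in\cE$, there is $g\in L^1([0,T],L^2)$, compactly supported in $[0,T]\times\omega$, such that the strong solution of \eqref{eq:main} satisfies $(u,\partial_tu)(T)=(0,0)$.
\end{enumerate}
\end{theorem}

For instance, if $\omega$ is a neighborhood of $\{x_4=0,\ x_3\geq0\}$ in $S^3$, the configuration left open in \cite{L}, then all data are controllable in time $2\pi$.

The sign of the nonlinearity only serves to ensure that uncontrolled solutions exist. We obtain (i)$\Rightarrow$(ii) as a case of the following statement.

\begin{theorem}\label{thm:general}
Let $p\in\{3,5\}$, and let $f(u)$ be the sum of $\pm|u|^{p-1}u$ and of a polynomial in $(u,\bar u)$ of degree less than $p$, with real coefficients. Suppose that Assumption \ref{GCC} holds and, if $p=3$, that $M$ has no conjugate points. Let $v^0$ and $v^1$ be strong solutions of $\Box v+v+f(v)=0$ on $[0,T/2]$ and $[T/2,T]$ respectively. Then there are $g\in C([0,T],L^2)$, compactly supported in $(0,T)\times\omega$, and a strong solution of
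\[
\Box u+u+f(u)=g\quad\text{on }[0,T]\times M,
\]
which has the Cauchy data of $v^0$ at time $0$ and those of $v^1$ at time $T$.
\end{theorem}

In particular, $\Box u+u^3=g$ is globally controllable in the linear time on flat tori and on all compact 3-manifolds of nonpositive curvature. This equation is the model given in \cite{CKX} for the uniform time problem.

\medskip

Let us describe the proof for $f(u)=u^5$. We use neither damping nor unique continuation. We first glue $v^0$ and $v^1$ near $t=T/2$. This gives a trajectory $v$ with the right endpoints, driven by a force which is not supported in $\omega$. We then add a rapidly oscillating linear wave $W$, created and absorbed in $\omega$. It has a large amplitude $\kappa$ on a fraction $\kappa^{-5}$ of space-time. The local averages of $W,\dots,W^4$ are then small, while that of $W^5$ is a function $F$ of order one. Thus $(v+W)^5$ behaves weakly like $v^5+F$, and the nonlinearity supplies a force.

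The main point is that $F$ can be chosen almost freely near $t=T/2$. We build $W$ from pairs of Gaussian beams running in opposite directions along a geodesic, so that the force is produced only where they cross. The geodesics are chosen at random, which prevents the beams from accumulating on caustics. Finally, a fixed point argument corrects all the errors exactly. It relies on a compactness property of the linear control operator which holds in the critical Strichartz space.

Several ideas come from earlier work. The use of a large auxiliary trajectory is Coron's return method \cite{Coron}. The generation of new forces by fast oscillations is due to Agrachev and Sarychev \cite{AS}; see Shirikyan \cite{Sh} for its combination with a fixed point theorem. Concentrating a perturbation to suppress its lower moments is the intermittency used by Buckmaster and Vicol \cite{BV}. Interacting waves serve as artificial sources in the inverse problems of Kurylev, Lassas and Uhlmann \cite{KLU}. The focusing argument for $p=3$ follows an idea of Feizmohammadi and Oksanen \cite{FO}.

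\begin{remark}
We give no bound on the cost of the control, and the energy of our trajectories is very large at intermediate times. We also prove nothing about the damped equation, so the stabilization questions raised in \cite{L} are not answered here. The cubic equation with conjugate points is not covered either (see Remark \ref{rmk:cubic}).
\end{remark}

The first section collects the linear and geometric tools. The second one constructs the waves $W$. The third one proves the two theorems. A reader who wants the general picture can start with Propositions \ref{prop:dense} and \ref{prop:waves} and go directly to Section \ref{sec:control}.

\subsection{Notation}

Functions take values in $\K=\R$ or $\C$. In nonlinear arguments we regard $\K$ as $\R$ or $\R^2$, and all spaces as real vector spaces. The nonlinearity $f$ is that of Theorem \ref{thm:general}, and $f_p(u)=\pm|u|^{p-1}u$ is its leading part. We write $P=\Box+1$, $Q=(0,T)\times M$, $L^aL^b=L^a((0,T),L^b(M))$ and
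\[
Y=L^5L^{10},\qquad Z=L^{10/9}L^{20/9}\subset L^1L^2 .
\]
A strong solution is one that belongs to $L^5L^{10}$ on its interval of definition, with $(u,\partial_tu)$ continuous in $\cE$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
\nor{\,|w|^j|W|^k}{Z}\leq C\nor{w}{Y}^j\nor{W}{L^{20}(Q)}^k\qquad(k\geq1,\ j\geq 0,\ j+k\leq5).
\end{equation}
The unit tangent bundle is $\pi:SM\to M$. Its Liouville measure $d\rho$ is invariant under the geodesic flow, and $\gamma_\rho$ is the geodesic with initial velocity $\rho\in SM$. Assumption \ref{GCC} is in force except in Sections \ref{sub:exist}, \ref{sub:beams} and \ref{sub:nec}.

\section{Preliminaries}

\subsection{Existence theory}\label{sub:exist}

The Strichartz estimates of Kapitanski \cite{Kap} give
\begin{equation}\label{eq:strichartz}
\nor{(z,\partial_tz)}{L^\infty((0,T),\cE)}+\nor{z}{Y}\leq C\big(\nor{(z,\partial_tz)(0)}{\cE}+\nor{Pz}{L^1L^2}\big).
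\end{equation}
Since $f$ is a smooth map from $Y$ to $L^1L^2$, they imply local existence and uniqueness of strong solutions of $Pu+f(u)=g$ for $g\in L^1L^2$. If $V\in L^{5/4}L^{5/2}$ and $G\in L^1L^2$, they also give a strong solution of $Pz+Vz=G$ on $[0,T]$ with any prescribed data: one divides $[0,T]$ into intervals on which $V$ is small. For $f(u)=|u|^4u$, strong solutions are global \cite{SS,IM}; see \cite[Section 1.1]{L} for the present setting.

\subsection{Linear control}

By compactness of $SM$, there are $0<t_1<t_2<T$ and an open set $\omega'\Subset\omega$ such that every geodesic meets $\omega'$ at some time in $(t_1,t_2)$. Fix a real function $\chi\in C_0^\infty((0,T)\times\omega)$ equal to $1$ on $[t_1,t_2]\times\omega'$. The linear observability theorem \cite{RT,BLR} states that
\begin{equation}\label{eq:obs}
\nor{(z,\partial_tz)(0)}{L^2\times H^{-1}}\leq C\nor{\chi z}{L^2(Q)}\qquad\text{if }Pz=0 .
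\end{equation}

\begin{prop}\label{prop:linear}
There are bounded linear maps $\cR:L^1L^2\to Y$ and $\cC:L^1L^2\to C([0,T],L^2)$ with the following properties.
\begin{enumerate}
\item[(a)] $\cC G$ is supported in $\supp\chi$, and $\cR G$ is a strong solution of $P\cR G=G+\cC G$ whose Cauchy data vanish at times $0$ and $T$.
\item[(b)] If $z$ is a strong solution of $Pz=G\in L^1L^2$ whose Cauchy data vanish at times $0$ and $T$, then $\cR G=z$.
\item[(c)] $\cR$ is compact from $Z$ to $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Lambda=(1-\Delta)^{1/2}$ and $U(t)=e^{it\Lambda}$. The indices $j,k$ range over $\{1,-1\}$. The solution of $Pz=G$ with zero initial data is
\[
\cS G(t)=\sum_j\frac{j}{2i}\Lambda^{-1}\int_0^tU(j(t-s))G(s)\,ds .
\]
Its Cauchy data at time $T$ vanish if and only if $DG=0$, where
\[
DG=\Big(\int_0^TU(-js)G(s)\,ds\Big)_j\in L^2\times L^2,\qquad D^*\phi(t)=\sum_jU(jt)\phi_j .
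\]
By \eqref{eq:obs}, $\Gamma=D\chi^2D^*$ is invertible on $L^2\times L^2$. Set
\[
\cC=-\chi^2D^*\Gamma^{-1}D,\qquad \cR=\cS(\Id+\cC).
\]
These operators commute with complex conjugation. Properties (a) and (b) follow from the definitions and \eqref{eq:strichartz}.

For (c) we use the pseudodifferential structure of $\Gamma$, as in \cite{DL}. Put
\[
\Gamma_{jk}(t)=\int_0^tU(-js)\chi^2(s)U(ks)\,ds,\qquad\text{so that }\ \Gamma=(\Gamma_{jk}(T))_{j,k}.
\]
The derivative of $U(-js)\chi^2U(-js)$ equals $-2ij\Lambda U(-js)\chi^2U(-js)$, up to an operator bounded on $L^2$. Hence $\Gamma_{j,-j}(t)$ maps $L^2$ to $H^1$, uniformly in $t$. By Egorov's theorem, $\Gamma_{jj}(t)$ is a bounded family of pseudodifferential operators of order $0$. The principal symbol of $\Gamma_{jj}(T)$ is the integral of $\chi^2(s,\gamma(s))$ along a geodesic, so it is positive. Let $B_j$ be a parametrix of $\Gamma_{jj}(T)$ and $B=\operatorname{diag}(B_1,B_{-1})$. Then $\Gamma^{-1}-B$ is compact on $L^2\times L^2$. Therefore $\cR$ differs by a compact operator $L^1L^2\to Y$ from
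\[
\cR_0G(t)=\cS G(t)-\sum_{j,k}\frac{j}{2i}\Lambda^{-1}U(jt)\Gamma_{jk}(t)B_k(DG)_k .
\]

Let $G$ range over a bounded set of $L^\infty(Q)$. The terms with $j\neq k$ are bounded in $L^\infty H^2\subset L^\infty W^{1/5,10}$. Up to a constant, the terms with $j=k$ are
\[
\Lambda^{-1}\big[U(jt)\Gamma_{jj}(t)B_jU(-jt)\big]\int_0^TU(j(t-s))G(s)\,ds .
\]
By the theorem of Seeger, Sogge and Stein \cite{SSS}, $U(t)$ maps $L^q(M)$ to $W^{-2|1/2-1/q|,q}(M)$ for $1<q<\infty$, uniformly for $|t|\leq T$. In particular it maps $L^{10}$ to $W^{-4/5,10}$. By Egorov's theorem again, the bracket is a bounded family of pseudodifferential operators of order $0$, so it is bounded on $W^{-4/5,10}$. Thus these terms are bounded in $L^\infty W^{1/5,10}$, and so is $\cS G$. Moreover $\partial_t\cR_0G$ is bounded in $L^\infty L^2$. By the Aubin-Lions lemma, $\cR_0$, and hence $\cR$, is compact from $L^\infty(Q)$ to $Y$.

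Finally, for $G\in Z$ and $N>0$ we have
\[
\nor{G\mathbf 1_{|G|>N}}{L^1L^2}\leq N^{-1/9}\nor{G}{Z}^{10/9}.
\]
So the image by $\cR$ of the unit ball of $Z$ lies within $CN^{-1/9}$ of a compact subset of $Y$, for every $N$. This proves (c).
\end{proof}

\subsection{Geodesics going from $\omega$ to $\omega$}

Set $\ell=(t_2-t_1)/2<T/2$ and $I=(\ell,T-\ell)$. Every geodesic meets $\omega$ at a time in $(-\ell,\ell)$. Let $\cP$ be the open set of those $\rho\in SM$ for which there exist $\ell_+,\ell_-\in(0,\ell)$ with
\begin{equation}\label{eq:perm}
\gamma_\rho(\ell_+)\in\omega,\qquad\gamma_\rho(-\ell_-)\in\omega .
\end{equation}
We call $\rho\in\cP$ \emph{good} if $\ell_\pm$ can be chosen so that, in addition,
\begin{equation}\label{eq:good}
\gamma_\rho(s)\neq\gamma_\rho(-s)\qquad\text{for }0<s\leq\min(\ell_+,\ell_-).
\end{equation}

\begin{lemma}\label{lem:geom}
The set $\cP$ meets every fiber $S_xM$, and almost every $\rho\in\cP$ is good. Consequently, for almost every $x\in M$ there is a good $\rho\in S_xM$.
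\end{lemma}

\begin{proof}
Let $\cP_\pm$ be the set of $\rho\in S_xM$ such that $\gamma_\rho(\pm s)\in\omega$ for some $s\in(0,\ell)$. These two open sets cover the sphere $S_xM$ and are exchanged by $\rho\mapsto-\rho$. So both are nonempty, and they intersect by connectedness.

Let $\mathcal N$ be the set of $\rho$ such that, for some $s\neq0$, we have $\gamma_\rho(s)=\gamma_\rho(-s)$ and $\dot\gamma_\rho(s)\neq\dot\gamma_\rho(-s)$. It is $\sigma$-compact. A geodesic cannot pass twice through a point with opposite velocities, since its velocity would vanish halfway. Hence the pairs $(s_1,s_2)$ with $\gamma(s_1)=\gamma(s_2)$ and $\dot\gamma(s_1)\neq\dot\gamma(s_2)$ are transversal crossings. They are isolated, and therefore countable. It follows that each orbit of the geodesic flow is in $\mathcal N$ at countably many times only. By Fubini's theorem and the invariance of $d\rho$, the set $\mathcal N$ has measure zero.

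Let $\rho\in\cP\setminus\mathcal N$. If $\gamma_\rho(s)\neq\gamma_\rho(-s)$ for all $s\in(0,\ell)$, then $\rho$ is good. Otherwise, let $s_0\in(0,\ell)$ be the first positive time of equality. Then $\gamma_\rho$ is $2s_0$-periodic. Since it meets the open set $\omega$, it does so at some nonzero time in $(-s_0,s_0)$. We can thus take $\min(\ell_+,\ell_-)<s_0$, and $\rho$ is good. The last assertion follows from Fubini's theorem, because $\cP\cap S_xM$ is open and nonempty.
\end{proof}

\subsection{Gaussian beams}\label{sub:beams}

Let $\cU$ be a small open subset of $SM$, such that an orthonormal basis of $\rho^\perp$ can be chosen smoothly on a neighborhood of $\overline\cU$. Transporting it along $\gamma_\rho$ gives Fermi coordinates
\[
(s,y)\mapsto\exp_{\gamma_\rho(s)}\big(y_1E_1(s)+y_2E_2(s)\big).
\]
There is $r_0>0$, depending only on $M$, such that they form a chart on every set $\{|s-s'|\leq2r_0,\ |y|\leq r_0\}$. Let $\mathsf R(s)$ be the curvature matrix of the Jacobi equation in this frame. For $\sigma>0$, define the $2\times2$ matrix $J(s)$ by
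\[
J''+\mathsf RJ=0,\qquad J(0)=\Id,\qquad J'(0)=i\sigma^{-1}\Id .
\]
Conservation of the Wronskians shows that $J$ is invertible, that $H=J'J^{-1}$ is symmetric, and that $J^*(\im H)J=\sigma^{-1}\Id$. Let $A=(\det J)^{-1/2}$ be the continuous branch with $A(0)=1$. Then
\begin{equation}\label{eq:detH}
\im H>0,\qquad\det\im H=\sigma^{-2}|A|^4 .
\end{equation}

\begin{lemma}\label{lem:beam}
Let $\sigma>0$, $0<r\leq r_0$ and $b\in C_0^\infty((-r,r),\R)$. For $\rho\in\cU$ and $0<h\leq1$, there is $\Phi_h\in C^\infty([-T,T]\times M,\C)$, depending smoothly on $\rho$, with the following properties.
\begin{enumerate}
\item[(a)] $\Phi_h(t,\cdot)$ is supported in $\{t-s\in\supp b,\ |y|\leq r\}$, hence within distance $2r$ of $\gamma_\rho(t)$.
\item[(b)] On this set $\Phi_h=e^{i(\psi(s,y)-t)/h}a_h(t,s,y)$, where $\psi$ does not depend on $h$, $a_h$ is bounded in $C^\infty$, and
\[
\psi=s+\tfrac12H(s)y\cdot y+O(|y|^3),\qquad a_h=b(t-s)A(s)+O(|y|+h).
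\]
Moreover $\im\psi\geq c|y|^2$ on the support of $a_h$.
\item[(c)] $|P\Phi_h|\leq Ch^2$.
\item[(d)] $|\Phi_h|\leq C$, $\ \int_M|\Phi_h(t,x)|\,dx\leq Ch$, and $\ \int_{\cU}|\Phi_h(t,x)|\,d\rho\leq Ch$.
\end{enumerate}
The constants do not depend on $h,\rho,t,x$.
\end{lemma}

\begin{proof}
The construction is classical \cite{Ral,KKL}, and we recall it to exhibit the dependence on $\rho$. We have
\[
e^{-i(\psi-t)/h}P\big(e^{i(\psi-t)/h}a\big)=\frac{\nabla\psi\cdot\nabla\psi-1}{h^2}\,a-\frac ih\big(2\partial_ta+2\nabla\psi\cdot\nabla a+a\Delta\psi\big)+Pa .
\]
We cancel the right-hand side with $\psi$ and $a=\sum_kh^ka_{(k)}$ formal power series in $y$. At order two, the eikonal equation is $H'+H^2+\mathsf R=0$, which holds. Each higher homogeneous part of $\psi$ solves a linear differential equation in $s$, and we take zero data at $s=0$. Each homogeneous part of each $a_{(k)}$ solves a linear differential equation along $\partial_t+\partial_s$, whose source involves terms already determined. At $s=0$ we take the datum $b(t)$ for the first one, which gives $b(t-s)A(s)$, and zero for the others. All these terms are supported in $\{t-s\in\supp b\}$ and are smooth in $\rho$.

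We truncate the series at a high order, and cut off in $y$ to a ball where $\im\psi\geq c|y|^2$. For each $t$, the support lies in a single chart, so this defines a function on $M$. Since $|y|^ke^{-c|y|^2/h}\leq C_kh^{k/2}$, we get (a), (b) and (c).

If $x$ has coordinates $(s',y)$ and $|s-s'|\leq h^{1/2}$, then $d(x,\gamma_\rho(s))\leq|y|+h^{1/2}$. Hence
\[
|\Phi_h(t,x)|\leq Ch^{-1/2}\int_{|s-t|\leq r+1}e^{-c'd(x,\gamma_\rho(s))^2/h}\,ds .
\]
The integral of the exponential in $x\in M$ is $O(h^{3/2})$. So is its integral in $\rho\in SM$, by invariance of $d\rho$. This gives (d).
\end{proof}

By \eqref{eq:detH}, the Gaussian integrals which will appear below are
\begin{equation}\label{eq:gauss}
h^{-1}\int_{\R^2}e^{-k\im H(s)y\cdot y/(2h)}\,dy=\frac{2\pi\sigma}{k|A(s)|^2},\qquad k>0 .
\end{equation}

\section{Forces created by high frequency waves}

\subsection{Attainable forces}

\begin{definition}\label{def:block}
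An elementary wave is a family $(X_h)_{0<h\leq1}$ of random functions in $C_0^\infty(Q,\K)$ such that, for a deterministic constant $C$,
\begin{gather}
PX_h=g_h+e_h,\qquad g_h\in C_0^\infty((0,T)\times\omega),\qquad|e_h|\leq Ch^2,\label{eq:B1}\\
|X_h|\leq C,\qquad\nor{X_h}{L^1(Q)}\leq Ch,\qquad\sup_{(t,x)\in Q}\E|X_h(t,x)|\leq Ch .\label{eq:B2}
\end{gather}
It produces the force $F$ if $h^{-1}\E f_p(X_h)\to F$ in the sense of distributions as $h\to0$. We denote by $\cD$ the set of all the forces produced by elementary waves.
\end{definition}

By \eqref{eq:B2}, $h^{-1}\E f_p(X_h)$ is bounded in $L^\infty(Q)$, so $\cD\subset L^\infty(Q)$. Multiplying $X_h$ by $\mu\in\K$ multiplies $F$ by $|\mu|^{p-1}\mu$. Choosing between two elementary waves with a fair coin produces the average of their forces. Thus $\cD$ is a vector space over $\K$, and it does not depend on the sign in $f_p$.

Let $L^1_IL^2$ be the space of the functions in $L^1L^2$ which vanish for $t\notin I$.

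\begin{prop}\label{prop:dense}
Suppose that $p=5$, or that $p=3$ and $M$ has no conjugate points. Then the closure of $\cD$ in $L^1L^2$ contains $L^1_IL^2$.
\end{prop}

\subsection{Proof of the density}

It is enough to treat $\K=\R$ and $f_p(u)=u^p$. By the Hahn-Banach theorem, we have to show that a function $\varphi\in L^\infty L^2$ orthogonal to $\cD$ vanishes on $I\times M$.

Let $\cU\subset SM$ be open, and let $k_\rho(t,s)$ be continuous on $\overline\cU\times\R^2$ and supported in $\{|t|\leq\ell,\ |s|\leq\ell+r_0\}$. We say that $k$ is an \emph{attainable kernel} on $\cU$ if, for every probability density $m\in C_0(I\times\cU)$ with compact support, $\cD$ contains the force $F$ defined by
\begin{equation}\label{eq:kernel}
\int_QF\phi=\int m(t_0,\rho)\Big(\iint k_\rho(t,s)\,\phi\big(t_0+t,\gamma_\rho(s)\big)\,dt\,ds\Big)dt_0\,d\rho .
\end{equation}
Constant multiples of attainable kernels are attainable.

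\begin{lemma}\label{lem:kernel}
Let $k^n$ be attainable kernels on $\cU$ with $\iint\sup_\rho|k^n_\rho|\,dt\,ds\leq C$. Assume that $k^n_\rho$ converges weakly to the Dirac mass at $(0,0)$ for each $\rho\in\cU$. Then every $\varphi\in L^\infty L^2$ orthogonal to $\cD$ vanishes almost everywhere on $I\times\pi(\cU)$.
\end{lemma}

\begin{proof}
Fix $m$, and let $F_n$ be the corresponding forces. For fixed $(t,s)$, the invariance of $d\rho$ gives
\[
\int m(t_0,\rho)\,\big|\phi(t_0+t,\gamma_\rho(s))\big|\,dt_0\,d\rho\leq C\nor{\phi}{L^1(Q)} .
\]
So $(F_n)$ is bounded in $L^\infty(Q)$. For continuous $\phi$ we have
\[
\int_QF_n\phi\longrightarrow\int m(t_0,\rho)\,\phi(t_0,\pi(\rho))\,dt_0\,d\rho ,
\]
and this extends to all $\phi\in L^1(Q)$ by density. For $\phi=\varphi$ the limit is zero. Since $m$ is arbitrary, the lemma follows.
\end{proof}

We now construct such kernels near a point $\rho_0\in\cP$, with $\ell_\pm$ as in \eqref{eq:perm}. Choose $r\leq r_0$, with $2r<\min(\ell_+,\ell_-)$, and a small neighborhood $\cU$ of $\rho_0$ such that
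\begin{equation}\label{eq:ends}
\overline B(\gamma_\rho(t),2r)\subset\omega\qquad\text{for }\rho\in\cU,\quad t\in[-\ell_-,-\ell_-+r]\cup[\ell_+-r,\ell_+].
\end{equation}
Let $\vartheta\in C_0^\infty((-\ell_-,\ell_+),[0,1])$ be equal to $1$ on $[-\ell_-+r,\ell_+-r]$. Take the beam of Lemma \ref{lem:beam}, with $b\geq0$ and $b\not\equiv0$, and set $\Psi_h=\vartheta(t)\Phi_h$. By \eqref{eq:ends}, $P\Psi_h$ is the sum of $[P,\vartheta]\Phi_h$, which is supported in $\omega$, and of a term $O(h^2)$.

Draw $(t_0,\rho)$ with density $m$, and two angles $\theta,\theta'$ uniformly in $[0,2\pi]$, all independently. Define
\begin{align*}
X^+_h(t_0+t,x)&=\re\big(e^{i\theta}\Psi_h(t,x)+e^{2i\theta}\Psi_{h/2}(t,x)\big),\\
X^-_h(t_0+t,x)&=\re\big(e^{i\theta'}\Psi_h(-t,x)\big).
\end{align*}
These functions are compactly supported in $Q$, because $t_0\in I$ and $\ell_\pm<\ell$. By Lemma \ref{lem:beam} and the boundedness of $m$, they satisfy \eqref{eq:B1} and \eqref{eq:B2}. Write $\E'$ for the expectation with $(t_0,\rho)$ fixed. Then $\E'X_h^+=0$, the odd moments of $X_h^-$ vanish, and at time $t_0+t$
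\begin{equation}\label{eq:moments}
\E'(X^+_h)^3=\tfrac34\re\big(\Psi_h^2\,\overline{\Psi_{h/2}}\big)(t),\qquad\E'(X^-_h)^2=\tfrac12|\Psi_h(-t)|^2 .
\end{equation}
The oscillating factors cancel in both expressions, leaving $e^{-4\im\psi/h}$ and $e^{-2\im\psi/h}$ respectively.

\begin{proof}[Proof of Proposition \ref{prop:dense} for $p=5$]
Take $\rho_0$ good and $\sigma=1$. By \eqref{eq:good}, after reducing $r$ and $\cU$ we may assume that
\[
d(\gamma_\rho(t),\gamma_\rho(-t))>4r\qquad\text{for }\rho\in\cU,\quad r_0\leq t\leq\min(\ell_+,\ell_-).
\]
For $|t|\geq r_0$, the supports of $\Psi_h(t,\cdot)$ and $\Psi_h(-t,\cdot)$ are then disjoint. For $|t|\leq r_0$, they both lie in the chart $\{|s|\leq2r_0\}$. They can only meet where $t-s$ and $-t-s$ belong to $\supp b$. There $|t|+|s|\leq r$, so $\vartheta(\pm t)=1$. The same holds with $\Psi_{h/2}(t,\cdot)$ in place of $\Psi_h(t,\cdot)$.

Let $X_h$ be $X^+_h+X^-_h$ or $-X^+_h$, according to an independent fair coin. This is an elementary wave. The term $(X_h^+)^5$, which lives along the whole ray, cancels in the expectation:
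\[
\E'X_h^5=\tfrac12\E'\big[(X^+_h+X^-_h)^5-(X^+_h)^5\big]=5\,\E'(X^+_h)^3\;\E'(X^-_h)^2 .
\]
By \eqref{eq:moments} and Lemma \ref{lem:beam}, at time $t_0+t$ this equals
\[
\tfrac{15}8\,e^{-6\im\psi/h}\Big(b(t-s)^3\,b(-t-s)^2\,|A(s)|^4\re A(s)+O(|y|+h)\Big)
\]
in the above chart, and it vanishes elsewhere. We integrate against a test function and set $y=h^{1/2}y'$. The volume form is $(1+O(|y|))\,ds\,dy$. By dominated convergence and \eqref{eq:gauss}, $X_h$ produces the force \eqref{eq:kernel} with
\[
k_\rho(t,s)=\tfrac{5\pi}8\,b(t-s)^3\,b(-t-s)^2\,|A(s)|^2\re A(s).
\]
Divide this kernel by $\frac{5\pi}{16}\int b^3\int b^2$, and let $\supp b$ shrink to $\{0\}$. Since $A(0)=1$, Lemma \ref{lem:kernel} applies, and $\varphi=0$ on $I\times\pi(\cU)$. Countably many sets $\cU$ cover the good points. By Lemma \ref{lem:geom}, $\varphi=0$ almost everywhere on $I\times M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense} for $p=3$]
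Take any $\rho_0\in\cP$, and $X_h=X_h^+$. By \eqref{eq:moments} and \eqref{eq:gauss}, the same computation shows that
\[
k_\rho(t,s)=\tfrac{3\pi}8\,\sigma\,\vartheta(t)^3\,b(t-s)^3\re A(s)
\]
is attainable for every $\sigma>0$. We localize it by letting $\sigma$ tend to $0$. The following estimates are uniform for $\rho\in\cU$ and $|s|\leq\ell+r_0$.

Write $J=J_0+i\sigma^{-1}J_1$, where $J_0$ and $J_1$ are the real Jacobi matrices with data $(\Id,0)$ and $(0,\Id)$. As there are no conjugate points, $\det J_1(s)\geq cs^2$. For $s\neq0$ the matrix $J_1^{-1}J_0$ is symmetric. Its eigenvalues satisfy $|\mu_j|\leq C/|s|$, and $s\mu_j\to1$ as $s\to0$. With the principal square root, we have
\[
\sigma^{-1}A(s)=\operatorname{sgn}(s)\,(\det J_1)^{-1/2}\,(\sigma\mu_1+i)^{-1/2}(\sigma\mu_2+i)^{-1/2},
\]
because both sides are continuous for $s\neq0$, have the same square, and have the same limit at $0$. The function $\re\big((z_1+i)^{-1/2}(z_2+i)^{-1/2}\big)$ is Lipschitz on $\R^2$ and vanishes at the origin. Hence $\sigma^{-1}|\re A(s)|\leq C\sigma/s^2$. On the other hand $J(\sigma s)\to(1+is)\Id$ as $\sigma\to0$, so $A(\sigma s)\to(1+is)^{-1}$ locally uniformly. Therefore, for small $\sigma$,
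\[
\sigma^{-1}|\re A(s)|\leq\frac{C\sigma}{\sigma^2+s^2},\qquad\text{and}\qquad\sigma^{-1}\re A\rightharpoonup\pi\delta_0 .
\]
Divide the kernel by $\frac{3\pi^2}{8}\sigma^2\int b^3$, and let $\sigma\to0$ while $\supp b$ shrinks to $\{0\}$. Lemma \ref{lem:kernel} applies, and we conclude as before since $\pi(\cP)=M$.
\end{proof}

\begin{remark}\label{rmk:cubic}
For $p=3$ the crossing term $\E'[(X_h^++X_h^-)^3-(X_h^+)^3]$ is identically zero. This is why we use focusing instead, and why conjugate points are excluded in that case.
\end{remark}

\subsection{Superposition of elementary waves}

An elementary wave produces a force of size $h$. We now add about $1/h$ independent copies. In order to use a fixed point theorem later, we treat finitely many forces at once.

\begin{prop}\label{prop:waves}
Let $F_0,\dots,F_d\in\cD$ and $\e>0$. There exist sequences $(W_n^k)_n$ in $C_0^\infty(Q,\K)$, $0\leq k\leq d$, bounded in $L^{20}(Q)$, with the following properties. For $\lambda\in[-1,1]^{d+1}$, set $W_{n,\lambda}=\sum_k\lambda_kW_n^k$.
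\begin{enumerate}
\item[(a)] $PW_{n,\lambda}=g_{n,\lambda}+e_{n,\lambda}$, where both terms are linear in $\lambda$, $g_{n,\lambda}\in C_0^\infty((0,T)\times\omega)$, and $\sup_\lambda\nor{e_{n,\lambda}}{L^\infty}\to0$.
\item[(b)] For every $\lambda$ and every $w\in Y$,
\[
f(w+W_{n,\lambda})-f(w)\rightharpoonup\sum_{k=0}^d\lambda_k^pF_k+E\quad\text{weakly in }Z,\qquad\text{with }|E|\leq\e(1+|w|^4).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $X_h^k$ be an elementary wave which produces $(d+1)F_k$. Draw $k$ uniformly in $\{0,\dots,d\}$, independently. Let $\bX_h$ be the $\K^{d+1}$-valued function whose $k$-th component is $X_h^k$ and whose other components vanish. It satisfies \eqref{eq:B1} and \eqref{eq:B2}. Since $p$ is odd,
\begin{equation}\label{eq:mix}
h^{-1}\E f_p(\lambda\cdot\bX_h)\longrightarrow\sum_k\lambda_k^pF_k .
\end{equation}
Let $\kappa\geq1$, to be fixed at the end. For $n\geq1$ put
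\[
h=\frac1{n\kappa^p},\qquad\bW=\kappa\sum_{j=1}^n\bX_{h,j},
\]
where the $\bX_{h,j}$ are independent copies of $\bX_h$. The components of $\bW$ are our candidates for the $W_n^k$. For every outcome, (a) holds with an error bounded by $C\kappa nh^2=O(1/n)$.

\medskip

\emph{Step 1: moments.} Let $l_1,\dots,l_q$ be real linear forms on $\K^{d+1}$, taken in a bounded set. At each point of $Q$, independence gives
\[
\E\prod_{i=1}^ql_i(\bW)=\kappa^q\sum_{\Pi}n(n-1)\cdots(n-|\Pi|+1)\prod_{S\in\Pi}\E\prod_{i\in S}l_i(\bX_h).
\]
The sum is over the partitions $\Pi$ of $\{1,\dots,q\}$, and $|\Pi|$ is the number of parts. By \eqref{eq:B2}, each expectation on the right is $O(h)$. So the term associated with $\Pi$ is $O(\kappa^{q-p|\Pi|})$, uniformly in $\kappa$, in $n$ and on $Q$. With $W=\lambda\cdot\bW$ and $\alpha$ a multi-index for the real coordinates of $\K$, we get
\begin{gather}
|\E W^\alpha|\leq C\kappa^{-1}\quad\text{for }1\leq|\alpha|<p,\qquad\big|\E f_p(W)-h^{-1}\E f_p(\lambda\cdot\bX_h)\big|\leq C\kappa^{-p},\label{eq:mean}\\
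\E|\bW|^{20}\leq C_\kappa ,\label{eq:high}
\end{gather}
where $C$ does not depend on $\kappa$, $n$ or $\lambda$. The bound \eqref{eq:high} also holds for $\bW^{(j)}=\bW-\kappa\bX_{h,j}$.

\medskip

\emph{Step 2: fluctuations.} Let $\mathfrak m$ be a monomial of degree between $1$ and $5$ in the real coordinates of $\K^{d+1}$, and let $\phi\in C(\overline Q,\R)$. Set
\[
\xi=\int_Q\mathfrak m(\bW)\phi,\qquad\xi_j=\int_Q\mathfrak m(\bW^{(j)})\phi .
\]
Since $\bX_{h,j}$ is bounded,
\[
|\mathfrak m(\bW)-\mathfrak m(\bW^{(j)})|\leq C_\kappa|\bX_{h,j}|\big(1+|\bW^{(j)}|^4\big).
\]
We use the Cauchy-Schwarz inequality, \eqref{eq:B2}, the independence of $\bX_{h,j}$ and $\bW^{(j)}$, and \eqref{eq:high}. They give
\[
\E|\xi-\xi_j|^2\leq C_{\kappa,\phi}\,h\int_Q\E|\bX_{h,j}|\;\E\big(1+|\bW^{(j)}|^8\big)\leq C_{\kappa,\phi}\,h^2 .
\]
As $\xi_j$ does not depend on $\bX_{h,j}$, the Efron-Stein inequality \cite[Theorem 3.1]{BLM} yields
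\[
\operatorname{Var}\xi\leq\sum_{j=1}^n\E|\xi-\xi_j|^2\leq C_{\kappa,\phi}\,nh^2=O(1/n).
\]

\medskip

\emph{Step 3: choice of an outcome.} Let $(\phi_i)$ be dense in $C(\overline Q,\R)$. By \eqref{eq:high}, we have $\nor{\bW}{L^{20}}\leq C_\kappa'$ with probability at least $1/2$. By Step 2 and Chebyshev's inequality, for each $N$ and all large $n$ there is an outcome satisfying this bound and
\[
\Big|\int_Q\big(\mathfrak m(\bW)-\E\,\mathfrak m(\bW)\big)\phi_i\Big|\leq\frac1N\qquad\text{for all }i\leq N\text{ and all }\mathfrak m .
\]
Letting $N\to\infty$, we obtain a deterministic sequence, which we relabel $\bW_n=(W_n^k)_k$. After a further extraction, each bounded sequence $\E\,\mathfrak m(\bW)$ converges weak-$*$ in $L^\infty(Q)$. Then $\mathfrak m(\bW_n)$ converges to the same limit, weakly in $L^{20/\deg\mathfrak m}(Q)$.

Finally, Taylor's formula reads
\[
f(w+W)-f(w)=f_p(W)+\sum_{1\leq|\alpha|<p}\frac1{\alpha!}\,\partial^\alpha f(w)\,W^\alpha .
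\]
Each $W_{n,\lambda}^\alpha$ is a linear combination of monomials of degree $|\alpha|$ in $\bW_n$. By H\"older's inequality, as in \eqref{eq:holder}, multiplication by $\partial^\alpha f(w)$ is bounded from $L^{20/|\alpha|}(Q)$ to $Z$. So every term converges weakly in $Z$. By \eqref{eq:mix} and \eqref{eq:mean}, the limit has the form stated in (b), with $|E|\leq C\kappa^{-1}(1+|w|^4)$. It remains to take $\kappa\geq C/\e$.
\end{proof}

\section{Controllability}\label{sec:control}

\subsection{Local control with finitely many additional forces}

We work under the assumptions of Theorem \ref{thm:general}. By local existence, $v^0$ and $v^1$ are both defined on an open interval $I'\subset I$ containing $T/2$. Let $\zeta(t)$ be smooth, equal to $1$ near $0$ and to $0$ near $T$, with $\supp\zeta'\subset I'$. Set
\begin{equation}\label{eq:ref}
v=\zeta v^0+(1-\zeta)v^1\in Y,\qquad G_0=Pv+f(v)\in L^1_IL^2 .
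\end{equation}
The function $v$ has the required Cauchy data at times $0$ and $T$.

With a time-dependent potential, the Geometric Control Condition does not imply linear controllability in general; see Liao, L\"u and Zhang \cite{LLZ} for counterexamples on domains. For the equation linearized at $v$, however, the obstruction has finite dimension, and forces in $\cD$ remove it.

\begin{lemma}\label{lem:local}
There exist $F_1,\dots,F_d\in\cD$, $\delta>0$, and a continuous map $\eta\mapsto(y(\eta),c(\eta))$ from $B_\delta=\{\nor{\eta}{Y}\leq\delta\}$ to $\{\nor{y}{Y}\leq1\}\times[-1,1]^d$, such that
\begin{equation}\label{eq:local}
y+\cR\Big[f(v+y)-f(v)+\sum_{k=1}^dc_kF_k\Big]=\eta .
\end{equation}
\end{lemma}

\begin{proof}
The left-hand side is a smooth map from $Y\times\R^d$ to $Y$ which vanishes at the origin. Its differential in $y$ at the origin is $L=\Id+\cR V$, where $V=f'(v)\in L^{5/4}L^{5/2}$. If $V$ is bounded, it maps $Y$ to $Z$, so $\cR V$ is compact on $Y$ by Proposition \ref{prop:linear}(c). In general, $V$ is a limit of bounded potentials in $L^{5/4}L^{5/2}$, and $\cR V$ is still compact. Thus $L$ is a Fredholm operator.

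We claim that $Y=LY+\cR(L^1_IL^2)$. Given $\eta\in Y$, let $z^0$ and $z^1$ solve $Pz+Vz=-V\eta$ with zero Cauchy data at times $0$ and $T$ respectively. Then $z=\zeta z^0+(1-\zeta)z^1$ has zero data at both ends, and
\[
Pz+V(z+\eta)+F=0,\qquad F=-[P,\zeta](z^0-z^1)\in L^1_IL^2 .
\]
We apply $\cR$ and use Proposition \ref{prop:linear}(b). This gives $L(z+\eta)+\cR F=\eta$, which proves the claim.

By Proposition \ref{prop:dense}, the image of $\cR\cD$ in the finite dimensional space $Y/LY$ is a dense subspace, hence the whole space. Choose $F_1,\dots,F_d\in\cD$ such that the $\cR F_k$ give a basis of $Y/LY$. The differential $(y,c)\mapsto Ly+\sum_kc_k\cR F_k$ is then onto, with finite dimensional kernel. The inverse function theorem, applied on a closed complement of this kernel, concludes the proof.
\end{proof}

\subsection{Controllability of arbitrary data}

\begin{proof}[Proof of Theorem \ref{thm:general}]
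Let $v$ and $G_0$ be given by \eqref{eq:ref}, and let $F_1,\dots,F_d$ and $\delta$ be given by Lemma \ref{lem:local}. By Proposition \ref{prop:dense}, there is $F_0\in\cD$ with
\[
\nor{\cR(G_0+F_0)}{Y}\leq\delta/4 .
\]
Next, choose $\e>0$ so small that $\nor{\cR E}{Y}\leq\delta/4$ whenever $|E|\leq\e(1+|v+y|^4)$ with $\nor{y}{Y}\leq1$. This is possible because such functions $1+|v+y|^4$ are bounded in $L^1L^2$. Apply Proposition \ref{prop:waves} to $F_0,\dots,F_d$ and $\e$.

For $\eta\in B_\delta$, write $y=y(\eta)$, $c=c(\eta)$ and
\[
\lambda=\big(1,c_1^{1/p},\dots,c_d^{1/p}\big),
\]
with real roots. All three depend continuously on $\eta$. Define
\begin{align*}
G_n(\eta)&=e_{n,\lambda}+f(v+y+W_{n,\lambda})-f(v+y)-F_0-\sum_{k=1}^dc_kF_k,\\
\cT_n(\eta)&=-\cR(G_0+F_0)-\cR G_n(\eta).
\end{align*}
By \eqref{eq:holder}, the maps $G_n:B_\delta\to Z$ are bounded uniformly in $n$. They are also Lipschitz functions of $(y,\lambda)$, uniformly in $n$, so they are equicontinuous in $\eta$. By Proposition \ref{prop:linear}(c), all the sets $\cT_n(B_\delta)$ lie in a single compact convex set $\mathcal K\subset Y$, which we may take to contain $0$. Let $\mathcal B=\mathcal K\cap B_\delta$. It is nonempty, compact and convex.

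For fixed $\eta$, Proposition \ref{prop:waves} shows that $G_n(\eta)$ converges weakly in $Z$ to some $E$ with $|E|\leq\e(1+|v+y|^4)$. Since $\cR$ is compact on $Z$, $\cT_n(\eta)$ converges strongly in $Y$, to a limit of norm at most $\delta/2$. By equicontinuity, the convergence is uniform on the compact set $\mathcal B$. Hence $\cT_n(\mathcal B)\subset\mathcal B$ for $n$ large. We fix such an $n$. By Schauder's theorem, there is $\eta\in\mathcal B$ with $\cT_n(\eta)=\eta$.

Inserting this equality in \eqref{eq:local}, we obtain
\[
y=-\cR G,\qquad G=G_0+e_{n,\lambda}+f(v+y+W_{n,\lambda})-f(v)\in L^1L^2 .
\]
By Proposition \ref{prop:linear}(a), $y$ is a strong solution of $Py=-G-\cC G$ with zero Cauchy data at times $0$ and $T$. Set $u=v+y+W_{n,\lambda}$. It has the regularity of a strong solution, and the same Cauchy data as $v$ at both ends. Moreover,
\[
Pu+f(u)=\big(G_0-f(v)\big)-\big(G+\cC G\big)+\big(g_{n,\lambda}+e_{n,\lambda}\big)+f(u)=g_{n,\lambda}-\cC G .
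\]
The right-hand side belongs to $C([0,T],L^2)$ and is compactly supported in $(0,T)\times\omega$. It is the desired control.
\end{proof}

\subsection{Necessity of the Geometric Control Condition}\label{sub:nec}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f(u)=|u|^4u$. Uncontrolled solutions are global and strong solutions are unique, so (i)$\Rightarrow$(ii) follows from Theorem \ref{thm:general}. The implication (ii)$\Rightarrow$(iii) is immediate. To prove (iii)$\Rightarrow$(i), we adapt the Gaussian beam argument of the linear theory \cite{Ral}.

Suppose that a geodesic $\gamma:[0,T]\to M$ does not meet $\omega$. For a compact set $K\subset\omega$, let $\mathcal A_K\subset\cE$ be the set of the data which can be driven to zero by a control in $L^1L^2$ supported in $[0,T]\times K$. Take the beam $\Phi_h$ of Lemma \ref{lem:beam} along $\gamma$, with $\sigma=1$, $b\not\equiv0$ and $2r<d(\gamma([0,T]),K)$. It vanishes on $[0,T]\times K$. Define
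\[
L_h(u_0,u_1)=\int_M\big(u_1\Phi_h(0)-u_0\,\partial_t\Phi_h(0)\big).
\]
By Lemma \ref{lem:beam}(b), the norm of $L_h$ on $\cE$ is at least $c\nor{\Phi_h(0)}{L^2}\geq c'h^{1/2}$ for small $h$.

Let $(u_0,u_1)\in\mathcal A_K$, and let $u$ be a corresponding controlled solution. Multiplying the equation by $\Phi_h$ gives
\[
L_h(u_0,u_1)=\int_Qf(u)\,\Phi_h+\int_Qu\,P\Phi_h .
\]
The last term is $O(h^2)$. Since $|u|^4\in L^1L^2$ and $\partial_tu\in L^\infty L^2$, we have $f(u)\in W^{1,1}((0,T),L^1(M))$. Moreover, $e^{it/h}\Phi_h$ and its time derivative are bounded uniformly in $h$. An integration by parts in time thus shows that the first term is $O(h)$.

The family $(h^{-1}L_h)$ is therefore unbounded in norm, but bounded at each point of $\mathcal A_K$. By the Banach-Steinhaus theorem, $\mathcal A_K$ is meager in $\cE$. So is the union of the $\mathcal A_K$ over a countable exhaustion of $\omega$ by compact sets. By Baire's theorem, (iii) fails.
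\end{proof}

\begin{remark}
Suppose that the controls are only required to vanish outside $\omega$. The same proof, with $K=\overline\omega$, shows that controllability in time $T$ still forces every geodesic of length $T$ to meet $\overline\omega$.
\end{remark}

\end{document}
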